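\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Proposition}[Lm]{Proposition}
\newtheorem{C}[Lm]{Corollary}
\newtheorem{R}[Lm]{Remark}
\newcommand{\Pb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Co}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\eps}{\varepsilon}
\title{A CENTRAL LIMIT THEOREM FOR THE NUMBER OF LIMIT CYCLES
OF A RANDOM POLYNOMIAL VECTOR FIELD}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider a planar vector field whose components are independent Kostlan
polynomials of degree $d$. We prove that the number of its limit cycles in any
fixed disk is asymptotically normal, with variance of order $d$ and rate of
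convergence $d^{-1/2+o(1)}$. The field is not assumed to be close to an
integrable one, and cycles of all sizes are counted. The main tool is a
distributional inequality showing that limit cycles much larger than
$d^{-1/2}$ are very rare. We obtain it by combining the monotonicity of rotated
vector fields with a change of the Gaussian field that puts a sink in the way
of a given trajectory.
\end{abstract}

\section{Introduction.}

{\bf 1.1.} The second part of Hilbert's sixteenth problem concerns the number
of limit cycles of a planar polynomial vector field of degree $d$. This number
is finite for each individual field [I], [E], and a recent preprint [O]
announces a bound depending only on $d$. The extremal fields are poorly
understood; they have at least $cd^4$ limit cycles [L2].

Brudnyi [B1] proposed to ask how many limit cycles a \emph{random} field has.
For small perturbations of a linear center he bounded the expected number in a
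fixed disk by $O(\log^2d)$, improved to $O(\log d)$ in [B2]. He also proved a
central limit theorem for sums of independent random variables counting zeros
of analytic functions. For the limit cycles themselves the normal law fails
near a center: in a closely related model Lundberg [L1] found a discrete limit
law. Infinitesimal perturbations are treated in [L1] and [KLN].

Much less has been published on fields that are not close to integrable ones.
For the Kostlan ensemble, Lundberg [L1] proved that the mean number of limit
cycles is at least $cd$. In the scaling limit he found the asymptotics of the
mean number of innermost cycles. He left open upper bounds and asymptotics for
the total number. In this paper we find the limit law of the total number.

Consider the system
\begin{equation}\label{sys}
\dot x=P(x,y),\qquad \dot y=Q(x,y),
\end{equation}
where $P$ and $Q$ are independent copies of the Kostlan polynomial
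$$
\sum_{i+j\le d}\xi_{ij}\sqrt{\frac{d!}{i!\,j!\,(d-i-j)!}}\;x^iy^j
$$
with independent standard normal $\xi_{ij}$. Fix $K>0$. Let $C_d$ be the number
of limit cycles of (\ref{sys}) contained in the disk
$D_K=\{x^2+y^2\le K^2\}$.

\medskip\noindent
{\bf Theorem A}\ \ {\em There are $m_K>0$ and $\sigma_K>0$ such that
$$
\E\,C_d=(m_K+o(1))\,d,\qquad \Var C_d=(\sigma_K^2+o(1))\,d .
$$
Moreover, for every $\beta>0$ and all sufficiently large $d$,
$$
\sup_{t\in\Rr}\left|\Pb\left(\frac{C_d-\E\,C_d}{\sqrt{\Var C_d}}\le t\right)
-\frac1{\sqrt{2\pi}}\int_{-\infty}^te^{-s^2/2}ds\right|\le d^{-1/2+\beta}.
$$}

Since $C_d$ is an integer, the exponent $1/2$ cannot be improved.

\begin{R}
{\rm The radius $K$ is arbitrary but fixed. We do not prove the theorem for the
whole plane. Near the line at infinity (\ref{sys}) becomes a slow--fast system,
and our constants deteriorate. We also have no closed formula for $m_K$ or
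$\sigma_K$.}
\end{R}

{\bf 1.2.} The polynomials $P,Q$ are almost independent at distances much
larger than $d^{-1/2}$. This does not by itself lead to a normal law, because
a closed orbit is not a local object. A family of long nested cycles could
appear or disappear all at once. The next inequality excludes this.

\medskip\noindent
{\bf Theorem B}\ \ {\em For every $A>0$ there is $C=C(A,K)$ with the following
property. For all large $d$, all $p\in D_K$ and all $R\ge1$, the probability
that some closed orbit in $D_K$ passes within $d^{-1/2}$ of $p$ and has
diameter at least $R\,d^{-1/2}$ is at most $CR^{-A}$.}

\medskip
A union bound gives

\begin{C}
For all $A,\beta>0$, with probability $1-O(d^{-A})$ every limit cycle in $D_K$
has diameter at most $d^{-1/2+\beta}$.
\end{C}

{\bf 1.3.} Theorem A has an analogue for components of excursion sets of
Gaussian fields, due to Beliaev, McAuley and Muirhead [BMM]; the law of large
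numbers for nodal components is due to Nazarov and Sodin [NS]. There the local
count is bounded by a number of critical points. No such bound is available for
limit cycles.

We use instead the invariance of the law of $P+iQ$ under multiplication by
$e^{i\theta}$, together with Duff's theory of rotated vector fields [D]. This
shows that all closed orbits are quantitatively hyperbolic with high
probability. We count such orbits by approximating the return map. The
subdivision by the size of derivatives in that step goes back to Yomdin [Y]
(cf.\ [BNZ]), and the final use of Jensen's inequality is as in [B1].

The proof of Theorem B follows the finite energy principle of percolation
theory (see [BK]): a trajectory exploring new territory has a chance to be
trapped at each step. The difficulty is that an analytic field cannot be
changed locally, and the trajectory may be very sensitive to the tail of any
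change. We overcome this by enclosing it between two orbits of slightly rotated
fields.

Section 2 states auxiliary results. We prove Theorem B in Section 3 and
Theorem A in Section 4. The auxiliary results are proved in Section 5. Nothing
below depends on [I], [E] or [O].

\section{Auxiliary results.}

{\bf 2.1.} We use the coordinate $z=\sqrt d\,(x,y)\in\Rr^2$ and write plane
vectors as complex numbers when convenient. Points of $\Co^2$ are denoted by
$\zeta$, and $\zeta\cdot\zeta'$ is the bilinear product. The open real disk
with center $a$ and radius $R$ is $B(a,R)$. The degree $d$ is large, and all
real points and radii are $O(\sqrt d)$. Constants $c,C>0$ depend only on $K$
and on the indices attached to them.

On $\Co^2$ put
$$
k(\zeta,\zeta')=\frac{(1+\zeta\cdot\bar\zeta'/d)^d}
{(1+|\zeta|^2/d)^{d/2}(1+|\zeta'|^2/d)^{d/2}},\qquad
dm=\frac{(d+1)(d+2)}{\pi^2d^2}\,\frac{dV(\zeta)}{(1+|\zeta|^2/d)^3}.
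$$
Then $k$ is the kernel of the orthogonal projection $\Pi$ of $L^2(m)$ onto the
space $H$ of functions $q(\zeta)(1+|\zeta|^2/d)^{-d/2}$, where $q$ is a
polynomial of degree at most $d$. Since $|k|$ is the $d$-th power of the cosine
of the Fubini--Study distance,
\begin{equation}\label{ker}
|k(\zeta,\zeta')|\le e^{-c\min(|\zeta-\zeta'|^2,\,d)}
\qquad(|\zeta|=O(\sqrt d)).
\end{equation}
Let $W$ be complex white noise based on $m$. Put $F_U=\Pi(1_UW)$ and
$F=F_{\Co^2}$. Fields $F_U$ with disjoint sets $U$ are independent. On $\Rr^2$
the field $F$ is distributed as a positive function times $P+iQ$. So we may
study the equation $\dot z=F(z)$ and count its limit cycles in the disk
$\mathcal D=\{|z|\le K\sqrt d\}$. The field $e^{i\theta}F$ has the same law
as $F$.

The restriction of $f\in H$ to $\Rr^2$ has a holomorphic extension, of modulus
at most $C|f|$ for $|{\rm Im}\,\zeta|\le10$. Hence its derivatives on
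$B(a,2R+5)$ are controlled by
$$
\|f\|_{a,R}=\sup\{|f(\zeta)|:\ |{\rm Re}\,\zeta-a|\le2R+10,\
|{\rm Im}\,\zeta|\le10\}.
$$
If $Y$ is a polynomial of degree $q$, then $Y(\zeta-a)\beta_a(\zeta)\in H$,
where $\beta_a$ is the multiple of
$(1+\zeta\cdot a/d)^{d-q}(1+|\zeta|^2/d)^{-d/2}$ with $\beta_a(a)=1$. For $d$
large in terms of $q$,
\begin{equation}\label{beta}
\beta_a\ge c\ \hbox{ on }B(a,2),\qquad
|\beta_a(\zeta)|\le C^qe^{-c|\zeta-a|^2}\quad(|\zeta|=O(\sqrt d)).
\end{equation}

Call a field $Z$ \emph{$\nu$-tame} on a disk if there $\|Z\|_{C^3}\le1/\nu$ and
$|Z|+|\det DZ|\ge\nu$. By the inverse function theorem, the following then
holds at distance at least $1$ from the boundary. The zeros are
$\nu^C$-separated, $\|DZ^{-1}\|\le\nu^{-C}$ at each zero, and
$|Z(z)|\ge\nu^C\min(1,{\rm dist}(z,\{Z=0\}))$.

\begin{Lm}\label{sup}
(a) If $U$ is at distance at least $x$ from $\zeta_0$, and
$x,|\zeta_0|=O(\sqrt d)$, then for $t\ge1$
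$$
\Pb\Bigl(\sup_{|\zeta-\zeta_0|\le20}|F_U|>te^{-cx^2}\Bigr)\le Ce^{-ct^2}.
$$
(b) Let $R\ge1$, $0<\eps<1/2$ and $\nu=(\eps/R)^C$. With probability at least
$1-\eps$, $\|F\|_{a,R}\le1/\nu$ and $F$ is $\nu$-tame on $B(a,R+2)$.
\end{Lm}

We need an operator on $H$ that imitates multiplication by a bump function. Let
$a$ be real and $2\le w\le d^{1/4}$. Put
$$
g(\zeta)=e^{-(\zeta-a)\cdot(\zeta-a)/w^2},\qquad
\Omega=\{|{\rm Re}\,\zeta-a|\le w^2,\ |{\rm Im}\,\zeta|\le w\}.
$$
Let $G$ be a fixed polynomial in $g$ without constant term, and let
$Tf=\Pi(1_\Omega Gf)$.

\begin{Lm}\label{mult}
For $f\in H$ and real $z$,
$$
|Tf(z)-G(z)f(z)|\le C\,e^{-cw^2-c|z-a|^2/w^2}\bigl(\sup_\Omega|f|+|f(z)|\bigr).
$$
\end{Lm}

\begin{Lm}\label{meas}
Let $U\supset\Omega$ be open and let $\rho$ be the Gaussian density of $f=F_U$
on $H$. Let $h\in H$ satisfy $\sup_\Omega|h|\le1$, and let $t\ge1$.

(a) Outside an event of probability $Ce^{-ct}$, for all complex
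$|\lambda|\le1$,
$$
\Bigl|\log\frac{\rho(f+T(h+\lambda f))}{\rho(f)}\Bigr|\le Ctw^6 .
$$
If $h=0$, the right side can be replaced by $C|\lambda|tw^6$.

(b) $\bigl|\log|\det(I+\lambda T)|\bigr|\le C|\lambda|w^6$ for
$|\lambda|\le cw^{-6}$. Every subinterval of $[-1,1]$ of length $\kappa\le1/2$
contains a point $\lambda$ with $|\det(I+\lambda T)|\ge\kappa^{Cw^6}$.
\end{Lm}

{\bf 2.2.} Let $\gamma$ be a closed orbit of $F$, parametrized by arclength.
Let $\kappa$ be the derivative of $\arg F$ along the left normal. The orbit is
hyperbolic when $\oint\kappa\ne0$. In that case the equation
\begin{equation}\label{omega}
\omega'=\kappa\omega+1
\end{equation}
has a unique periodic solution. It is positive if $\gamma$ attracts and
negative if $\gamma$ repels, and $\min|\omega|\ge1/\max|\kappa|$. It is the
normal velocity of $\gamma$ when $F$ is rotated.

Call $\gamma$ \emph{$\eps$-regular} ($\eps<1/2$) if it is hyperbolic,
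$|F|\ge\eps$ and $|\omega|\le1/\eps$ on $\gamma$, and
$\|F\|_{C^3}\le1/\eps$ within distance $1$ of $\gamma$. The constant $C_0$ in
the next two lemmas is absolute.

\begin{Lm}\label{tube}
Let $\gamma$ be $\eps$-regular and attracting, and let
$0<\delta\le\eps^{C_0}$. Near $\gamma$ there is a function $y$ with
$|\nabla y|\le\eps^{-C_0}$ and the following properties. The tube
$V=\{|y|\le\delta\}$ is an annulus that contains the $\delta^2$-neighbourhood
of $\gamma$ and lies in its $\delta^{1/2}$-neighbourhood.

(a) A Lipschitz curve with $|\dot z-F(z)|\le\delta^2$ that starts in $V$ stays
in $V$. Its nearest point on $\gamma$ moves forward with speed between
$|\dot z|/2$ and $2|\dot z|$. While $|y|\ge\delta/2$, the function $|y|$
decreases at a rate at least $\delta^2$ per unit length.

(b) A field that is $\delta^2$-close to $F$ in $C^1(V)$ has exactly one closed
orbit meeting $V$. This orbit is hyperbolic and attracts $V$.

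For repelling $\gamma$ the same holds in reversed time.
\end{Lm}

In particular, no other closed orbit of $F$ comes within $\eps^{2C_0}$ of
$\gamma$.

\begin{Lm}\label{saddle}
Let $B$ be a real linear map of the plane with
$\|B\|,\|B^{-1}\|\le1/\nu$, where $\nu<1/2$, and let $0<\eta\le\nu^{C_0}$. Let
$\Gamma_1,\dots,\Gamma_n$ be disjoint $C^1$ curves in $\{0<|z|\le r\}$. Suppose
that each is closed or has both ends on $|z|=r$, and that each meets
$\{|z|\le r\eta^{C_0}\}$. Suppose also that the velocity of $\Gamma_j$ makes an
angle at most $\eta^2$ with $e^{i\theta_j}Bz$, where the $\theta_j$ are
$\eta$-separated modulo $\pi$. Then $n\le4$.
\end{Lm}

\begin{Proposition}\label{reg}
Let $R\ge1$, $0<\eps<1/2$ and $\eps_1=(\eps/R)^C$. With probability at least
$1-\eps$, we have $\|F\|_{a,R}\le1/\eps_1$, and every closed orbit
$\gamma\subset B(a,R)$ is $\eps_1$-regular and satisfies
\begin{equation}\label{bdry}
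\bigl|\max_\gamma|z|-K\sqrt d\,\bigr|\ge\eps_1 .
\end{equation}
\end{Proposition}

Thus almost surely every closed orbit is a hyperbolic limit cycle.

\begin{Proposition}\label{count}
If $\eps$ is small, $1\le R\le1/\eps$ and $\|F\|_{a,R}\le1/\eps$, then $B(a,R)$
contains at most $(R\log(1/\eps))^C$ closed orbits that are $\eps$-regular.
\end{Proposition}

Let $N(a,R)$ be the number of closed orbits in $B(a,R)$. The two propositions
give
\begin{equation}\label{mom}
\Pb\bigl(N(a,R)>(Rt)^C\bigr)\le e^{-t}\quad(t\ge2),\qquad
\|N(a,R)\|_{L^q}\le C_qR^C .
\end{equation}

\section{Proof of Theorem B.}

Summation over dyadic $R$ reduces Theorem B to the following statement.

\begin{Proposition}\label{long}
The probability that $B(a_0,R)$ contains a closed orbit of diameter at least
$R/10$ is at most $C_AR^{-A}$, for every $A$.
\end{Proposition}

We may assume that $R$ is large. Put
$$
w=\log R,\qquad u=3w^2,\qquad \tau=e^{-w^{3/2}},\qquad
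\ell_1=\lceil w^{20}\rceil,\qquad \ell_2=\lfloor e^{w^{1/20}}\rfloor .
$$
Below $\ell$ is either $\ell_1$ or $\ell_2$. We put $p=e^{-(\log\ell)^9}$ and
$\nu=\ell^{-C_1}$, with a large constant $C_1$. Note that $\tau$ is smaller
than every power of $1/R$, while $p=R^{-o(1)}$.

\medskip
{\bf 3.1.} We first study one \emph{block}, centered at a real point $a$. Take
$g,\Omega,T$ as in Section 2.1 with $G=g$. Let
$$
U=\{|{\rm Re}\,\zeta-a|<2w^2,\ |{\rm Im}\,\zeta|<2w\},\qquad f=F_U .
$$
Let $0\le\chi\le1$ be a smooth function that equals $1$ on $B(a,5w^2/2)$ and is
positive exactly on $B(a,u)$. The noise outside $U$ will be frozen. It produces
a smooth field $Z_0$, which we assume to satisfy
\begin{equation}\label{out}
|Z_0|\le w\ \hbox{ on }B(a,2\ell),\qquad
\|Z_0\|_{C^3(B(a,3w^2/2))}\le\tau^2 .
\end{equation}
Let $s$ be uniform on $[0,\nu]$ and independent of $f$. Put
$$
f'=(I+isT)^{-1}f,\qquad Z=Z_0+\chi f',\qquad Z_s=(1+is\chi g)Z .
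$$
For fixed $f'$, increasing $s$ turns $Z_s$ strictly to the left in $B(a,u)$ and
does not change it elsewhere.

Call $f'$ \emph{bounded} if $|f'|\le2w$ on $\Omega\cup B(a,2\ell)$ and
$|f'|\le\tau^2$ on $B(a,2\ell)\setminus B(a,5w^2/2)$. In that case Lemma
\ref{mult} and (\ref{out}) give
\begin{equation}\label{close}
|Z_s-(Z_0+f)|\le\tau\quad\hbox{on }B(a,2\ell).
\end{equation}
Since $\sup_\Omega|Tf'|\le Cw^6\sup_\Omega|f'|$, we have
$\sup_\Omega|f'|\le2\sup_\Omega|f|$. So by Lemmas \ref{sup} and \ref{mult},
$f'$ is bounded with probability at least $1-e^{-cw^2}$.

Let $e\in\partial B(a,u)$ be a point whose backward $Z_0$-orbit reaches
$\partial B(a,2\ell)$ without entering $B(a,u)$. Define two events.
\begin{description}
\item[Hit:] the $Z_s$-orbit of $e$ meets $\overline B(a,2)$ within arclength
$\ell$.
\item[Stop:] there is a Lipschitz curve
$z:[0,\infty)\to\overline B(a,2\ell)$ with $z(0)=e$ and
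$|\dot z-(Z_0+f)(z)|\le3\tau$.
\end{description}
The second event depends only on $f$, and is closed by the Arzel\`a--Ascoli
theorem.

\begin{Lm}\label{block}
If $\Pb({\rm Hit})\ge\ell^{-10}$, then $\Pb({\rm Stop})\ge p$.
\end{Lm}

{\bf Proof.} Let $\eta=\nu^{C_2}$. We take $C_2$ so large that each of the
finitely many factors $\nu^{-C}$ below is at most $\eta^{-1/100}$.

\emph{Step 1. Many values of $s$ hit.} Let $\Pb_0$ be the law under which $s$
is uniform and $f'$ is an independent copy of $F_U$. The true law of $(s,f')$
has density
$$
J=|\det(I+isT)|^2\,\rho(f'+isTf')/\rho(f')
$$
with respect to $\Pb_0$. Call $f'$ \emph{good} if it is bounded, $Z$ is
$\nu$-tame on $B(a,2w)$, and $|J-1|\le\ell^{-11}$ for all $s\in[0,\nu]$. On
$B(a,2w)$ both $Z_0$ and, with overwhelming probability, $F_{\Co^2\setminus U}$
have $C^3$ norm below $\tau$. So Lemmas \ref{sup} and \ref{meas} show that
$\Pb_0(f'\hbox{ is not good})\le\ell^{-11}$ if $C_1$ is large.

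Let $S=S(f')$ be the set of $s$ for which Hit occurs. By the hypothesis, with
$\Pb_0$-probability at least $\ell^{-10}/4$,
\begin{equation}\label{many}
f'\hbox{ is good and }\ |S|\ge\nu\ell^{-10}/4 .
\end{equation}
In Steps 2 and 3 we fix such an $f'$.

\emph{Step 2. Two barriers.} Let $s\in S$. On an arc of length at most $\ell$,
the points where the radial component of the unit tangent is below $1/(4\ell)$
in modulus account for a set of radii of measure at most $1/4$. By tameness,
the radii $\varrho\in[2,3]$ for which $|Z|<\nu^C$ somewhere on
$\partial B(a,\varrho)$ also have measure at most $1/4$. By Fubini's theorem
there is $\varrho\in[2,3]$ such that $|Z|\ge\nu^C$ on $\partial B(a,\varrho)$
and, for $s$ in a subset of $S$ of at least half the measure, the first hit of
this circle has radial component at least $1/(4\ell)$.

For these $s$, let $\Gamma_s$ be the $Z_s$-orbit through $e$, taken from
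$\partial B(a,2\ell)$ to this first hit. All $\Gamma_s$ have a common initial
part. Lift them to the universal cover of the annulus between the two circles.
If $s<s'$, then $\Gamma_{s'}$ leaves $\Gamma_s$ to the left on entering
$B(a,u)$. Once it is on the left of a lift of $\Gamma_s$, it cannot return to
that lift. So the lifted endpoints are monotone in $s$. Moreover, if two
endpoints differ by less than a full turn, the two arcs are disjoint in the
plane after they separate.

The lifted endpoints lie in an interval of $\ell$ radians. Hence we can choose
at least $\nu^C/\eta$ values of $s$, mutually $6\eta$-separated, whose
endpoints lie within one radian.

Let $z_*\in B(a,w+1)$ be a zero of $Z$. On $B(z_*,\eta^3)$ the direction of
$Z_s$ is within $\eta^2$ of that of $e^{i\theta_s}DZ(z_*)(z-z_*)$, where
$\theta_s=\arctan(sg(z_*))$. Our values $\theta_s$ are $\eta$-separated. By
Lemma \ref{saddle}, at most four of the arcs enter $B(z_*,\eta^{C_0+3})$.
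Discard these for every $z_*$. This removes at most $\nu^{-C}$ values of $s$.
By the pigeonhole principle, two of the remaining values $s_1<s_2$, with
endpoints $q_1,q_2$, satisfy
\begin{equation}\label{pair}
6\eta\le s_2-s_1\le\eta^{0.99},\qquad |q_1-q_2|\le\eta^{0.99},\qquad
|Z|\ge\eta^{C_0+4}\ \hbox{ on }\Gamma_{s_i}\cap B(a,w).
\end{equation}

Continue $\Gamma_{s_1}$ beyond $q_1$ by arclength $\eta^{1/3}$. Let
$z_1\in\eta\Z^2$ be within $\eta$ of the point reached. Take Cartesian
coordinates $(x,y)$ with origin $z_1$ and with the $x$-axis along
$Z_{s_1}(q_1)$. On $B(q_1,2\eta^{1/3})$ we have $|Z|\ge\nu^C$, and for
$s\in[s_1,s_2]$ the direction of $Z_s$ is within $\eta^{0.32}$ of the $x$-axis.

Put $r=\eta^{0.4}$ and $r_0=\eta^{1/2}$. Continue both arcs to the line
$x=-r$. The continuations are disjoint, lie in $B(a,\varrho)$, and satisfy
$|y|\le\eta^{0.6}$. Also $B(z_1,2r)\subset B(a,\varrho)$. So the two continued
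arcs avoid $B(z_1,r)$. Together with a segment $I$ of the line $x=-r$ they
bound a closed region $\mathcal R\subset\overline B(a,2\ell)$.

\emph{Step 3. A sink behind $I$.} Fix an integer $n\ge5(C_0+7)$. Define $g_1$
and $T_1$ as in Section 2.1, with center $z_1$, width $w_1=\log\ell$ and
$G_1=1-(1-g_1)^n$. By Lemma \ref{meas}(b), choose
$\lambda\in[1-\eta^n,1]$, depending only on $z_1$, with
$|\det(I-\lambda T_1)|\ge\eta^{Cw_1^6}$. Put $\mu=r_0^{2n-1}\nu^{-2}$. Let
$h\in H$ be the function equal to $-\mu(z-z_1)\beta_{z_1}(z)$ on $\Rr^2$, with
$z-z_1$ written as a complex number. Define
$$
\Phi_{z_1}(f)=f+T_1(h-\lambda f).
$$
We claim that \emph{if $s\in[s_1+2\eta,s_2-2\eta]$ and $f=f'+isTf'$, then
$\Phi_{z_1}(f)$ belongs to the event} Stop.

By Lemma \ref{mult} and (\ref{close}), the field $Z_0+\Phi_{z_1}(f)$ is within
$2\tau$ of $Z_s$ on $B(a,2\ell)\setminus B(a,w/2)$. Here we use
$w^2/w_1^2\ge w^{1.9}$. By a partition of unity we get a smooth field $Z^*$
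that is within $2\tau$ of $Z_0+\Phi_{z_1}(f)$ on $B(a,2\ell)$ and equals $Z_s$
outside $B(a,w)$. Lemma \ref{mult} also gives, on $B(a,w)$,
\begin{equation}\label{star}
Z^*=bZ_s+G_1h+E,\qquad b=1-\lambda+\lambda(1-g_1)^n,\qquad |E|\le\eta^{10n},
\end{equation}
because $e^{-cw_1^2}$ is smaller than every power of $1/\ell$. With
$t=|z-z_1|$ we have
$$
b\ge c\min(1,t/w_1)^{2n},\qquad |G_1h|\le C\mu\min(1,t).
$$

On the two continued arcs $t\ge r$. By (\ref{pair}), on their parts in $B(a,w)$
the angle between $Z^*$ and $Z_s$ is at most
$$
\nu^{-C}(r_0/r)^{2n-1}\eta^{-C_0-4}+\eta^3\le\eta^2 .
$$
On $B(a,w)$ we have $g\ge1/e$, so $Z_s$ makes an angle at least $\eta/2$ with
$Z_{s_1}$ and with $Z_{s_2}$. Hence $Z^*$ points strictly into $\mathcal R$
along these parts. Outside $B(a,w)$ the field $Z^*=Z_s$ lies between $Z_{s_1}$
and $Z_{s_2}$. Therefore the $Z^*$-orbit of $e$ can leave $\mathcal R$ only
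through $I$.

Suppose that it does. In the rectangle $-r\le x\le-r_0/2$, $|y|\le r_0/2$, the
term $G_1h$ points towards $z_1$, and $E$ is negligible compared with $bZ_s$.
So $x$ increases and $d|y|/dx\le C\eta^{0.32}$. Since
$\eta^{0.6}+C\eta^{0.72}<r_0/2$, the orbit enters $B(z_1,r_0)$. On the boundary
of this disk the outward component of $Z^*$ is at most
$$
4r_0^{2n}/\nu-\mu r_0/2+\eta^{10n}<0 .
$$
So the orbit stays in the disk. In either case it stays in
$\overline B(a,2\ell)$ for all positive time. This proves the claim.

\emph{Step 4.} By (\ref{many}), Step 3 and the bound on $J$, with probability
at least $\eta^2$ there is a point $z_1\in\eta\Z^2\cap B(a,3)$ with
$\Phi_{z_1}(f)\in{\rm Stop}$. So for one fixed $z_1$ this happens with
probability at least $\eta^5$. Change variables by $\Phi_{z_1}$ and apply Lemma
\ref{meas}(a) with $t=w_1^2$. We obtain
$$
\Pb({\rm Stop})\ge\eta^{Cw_1^6}\,e^{-Cw_1^8}\,(\eta^5-Ce^{-cw_1^2})
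\ge e^{-w_1^9}=p.\qquad\Box
$$

{\bf 3.2.} Fix $\ell$, a point $z_0\in B(a_0,R+1)$ and a coset $\mathcal L$ of
$10\ell\Z^2$ in $\Z^2$. Place a block at each
$a\in\mathcal L\cap B(a_0,R+2\ell)$ with $|a-z_0|>3\ell$. Denote its data by
$(s_a,f_a)$, with independent $s_a$. Let $Z_0$ be the field produced by the
noise outside all the sets $U$. Thus $F=Z_0+\sum f_a$, and all these data are
independent.

Define $\widetilde F$ to be the field $Z_s$ of the block $a$ on each disk
$B(a,u)$, and $Z_0$ elsewhere. By Lemma \ref{sup} and (\ref{close}), with
probability at least $1-e^{-cw^2}$ condition (\ref{out}) holds in every block
and
\begin{equation}\label{glob}
|\widetilde F-F|\le2\tau\ \hbox{ on }B(a_0,R+2),\qquad
|F-Z_0-f_a|\le\tau\ \hbox{ on each }B(a,2\ell).
\end{equation}

Follow the $\widetilde F$-orbit of $z_0$ while it stays in $B(a_0,R+2)$. Number
the blocks in the order in which it first touches their circles
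$\partial B(a,u)$. The first contact with the $j$-th block defines a point $e$
as in Section 3.1, and hence events ${\rm Hit}_j$ and ${\rm Stop}_j$.

\begin{Lm}\label{mart}
With probability at least $1-e^{-cw^2}$ there is no $n$ such that none of the
events ${\rm Stop}_j$, $j\le n$, occurs, while at least
$\max(4n\ell^{-10},w^2/p)$ of the events ${\rm Hit}_j$, $j\le n$, occur.
\end{Lm}

{\bf Proof.} Condition on a field $Z_0$ satisfying (\ref{out}) in every block.
The $j$-th block and its point $e$ are determined by the data of the preceding
blocks. Its own data are independent of these. By Lemma \ref{block}, the
conditional expectation of $(1+p1_{{\rm Hit}_j})(1-1_{{\rm Stop}_j})$ is at
most
$$
1+p\,\Pb({\rm Hit}_j)-\Pb({\rm Stop}_j)\le1+p\ell^{-10},
$$
where the probabilities are conditional. Hence the products
$$
\prod_{j\le n}\frac{(1+p1_{{\rm Hit}_j})(1-1_{{\rm Stop}_j})}{1+p\ell^{-10}},
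$$
stopped when no new block is touched, form a nonnegative supermartingale. For
an $n$ as in the statement the product is at least $e^{w^2/4}$. Apply the
maximal inequality. $\Box$

\medskip
{\bf 3.3.} The event Hit requires the orbit to reach the center of a block soon
after its first contact with the block. We show that a long curve has an arc on
which this happens often.

Let $\gamma$ be a unit speed curve, and consider an arc of it starting at time
$t_0$. Put $v=u+2$. Call a time $t$ \emph{$\ell$-fresh} for this arc if
$$
|\gamma(t)-\gamma(t_0)|>5\ell,\qquad
|\gamma(t')-\gamma(t)|>v\ \hbox{ for all }t_0\le t'<t-\ell/2 .
$$
Call a point of $\Z^2$ $\ell$-fresh if it is within $1$ of $\gamma(t)$ for some
$\ell$-fresh $t$.

\begin{Lm}\label{fresh}
Let $\gamma$ have diameter at least $R/10$, and let its length in any disk of
radius $r\ge1$ be at most $w^2r^2$. Then there are $\ell\in\{\ell_1,\ell_2\}$
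and an arc of $\gamma$ with the following property. If $n$ is the number of
points of $\Z^2$ within $u+1$ of the arc, and $n_*$ is the number of
$\ell$-fresh points, then
$$
n_*\ge\max(n/\ell^2,\ \ell^3w^2/p).
$$
\end{Lm}

{\bf Proof.} Put $\Delta=\ell_2/w^{10}$.

Suppose first that some arc of length at most $\ell_2/2$ has its ends at
distance at least $\Delta$. Take this arc and $\ell=\ell_1$. Let $t_j$ be the
first time at which the distance from $\gamma(t_0)$ equals $j(v+1)$. There are
at least $\ell_2/(4w^{12})$ such times. If $t_j-t_{j-1}\le\ell_1/2$ and
$j>5\ell_1$, then $t_j$ is $\ell_1$-fresh. The first condition fails for at
most $\ell_2/\ell_1$ indices. So $n_*\ge\ell_2/w^{13}$, while
$n\le\ell_2w^3$. This suffices, since $\ell_1^3w^2/p=e^{O((\log w)^9)}$.

Otherwise every arc of length $\ell_2/2$ has diameter less than $\Delta$. Take
the whole curve and $\ell=\ell_2$. We claim that each point $\gamma(t)$ farther
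than $6\ell_2$ from the starting point is within $\Delta$ of a point with fresh
time. If not, we find successively times $t=t^0>t^1>\dots>t^J$, with
$J=\lfloor\Delta/v\rfloor$, such that
$$
t^{j+1}<t^j-\ell_2/2,\qquad|\gamma(t^{j+1})-\gamma(t^j)|\le v .
$$
The time intervals $[t^j-\ell_2/2,t^j]$, $j<J$, are disjoint, and their images
lie within $2\Delta$ of $\gamma(t)$. Their total length is at least
$\Delta^2w^{10}/(4v)>w^2(2\Delta)^2$, a contradiction. The claim gives
$n_*\ge(n-C\ell_2^2)/(C\Delta^2)$. This suffices, since $n\ge R/10$ and
$\ell_2^5w^2/p=R^{o(1)}$. $\Box$

\medskip
{\bf 3.4. Proof of Proposition \ref{long}.} By Proposition \ref{reg}, there is
$\eps=R^{-C_A}$ such that, outside an event of probability $R^{-A}$, we have
$\|F\|_{a_0,R}\le1/\eps$ and all closed orbits in $B(a_0,R)$ are
$\eps$-regular. Put $\delta=\eps^{C_0}$.

Make the construction of Section 3.2 for both values of $\ell$, all cosets
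$\mathcal L$, and all $z_0$ in a grid of mesh $\delta^2/2$. The number of
choices is a power of $R$. So we may assume that (\ref{glob}) and the
conclusion of Lemma \ref{mart} hold for all of them. Suppose that
$\gamma\subset B(a_0,R)$ is a closed orbit of diameter at least $R/10$. Since
$-F$ has the law of $F$, it is enough to reach a contradiction when $\gamma$
attracts.

One lap of $\gamma$ satisfies the hypothesis of Lemma \ref{fresh}. Indeed,
suppose that a horizontal unit segment contains a point of $\gamma$ where
$|{\rm Im}\,F|\ge|{\rm Re}\,F|$. By Jensen's inequality, ${\rm Im}\,F$ has at
most $C\log(1/\eps)$ zeros on the segment. A closed orbit meets a transversal
at most once, so $\gamma$ meets the segment at most $C\log(1/\eps)$ times. The
same holds for vertical segments. Integrating, we see that $\gamma$ has length
at most $C_Aw$ in every unit square.

Take $\ell$ and the arc given by Lemma \ref{fresh}. Choose a grid point $z_0$
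within $\delta^2$ of its starting point. Choose a coset $\mathcal L$ containing
at least $n_*/(100\ell^2)$ fresh points. Since $4\tau\le\delta^2$, Lemma
\ref{tube}(a) shows that the $\widetilde F$-orbit of $z_0$ follows $\gamma$ at
distance at most $\delta^{1/2}$. While it follows our arc it touches at most
$n$ blocks. The event Hit occurs at every fresh point of $\mathcal L$, by the
definition of freshness and the speed bound in Lemma \ref{tube}(a). The number
of these points is at least $\max(4n\ell^{-10},w^2/p)$.

On the other hand, Stop occurs in no block. Otherwise we could continue the
orbit from $e$ by a curve with $|\dot z-F(z)|\le4\tau$ that stays forever in a
disk of radius $2\ell$. By Lemma \ref{tube}(a) such a curve keeps going around
$\gamma$, whose diameter exceeds $5\ell$. This contradicts Lemma \ref{mart}.
$\Box$

\section{Proof of Theorem A.}

{\bf 4.1.} Let $z(\gamma)$ be the lower left corner of the smallest coordinate
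rectangle containing $\gamma$. It is a Lipschitz function of $\gamma$ in the
Hausdorff metric, and it is within $2\,{\rm diam}\,\gamma$ of every point of
$\gamma$. Let $\varphi\ge0$ be a Lipschitz function supported in $B(0,2)$ with
$\sum_{a\in\Z^2}\varphi(z-a)=1$. Put
$$
N_a=\sum_{\gamma\subset\mathcal D}\varphi(z(\gamma)-a),\qquad\hbox{so that}
\qquad C_d=\sum_aN_a .
$$
Only $O(d)$ terms are nonzero. Let $N_a'$ be the number of closed orbits in
$\mathcal D$ that meet $B(a,1)$.

Split the orbits according to the dyadic size of their diameter. By
Proposition \ref{long}, (\ref{mom}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{loc}
\|N_a\|_{L^q}+\|N_a'\|_{L^q}\le C_q .
\end{equation}
For the same reason, with probability $1-O(R^{-A})$ all orbits contributing to
$N_a$ or $N_a'$ lie in $B(a,R)$.

\begin{Lm}\label{comp}
Let $F,F'$ be fields of our ensemble, of degrees $d,d'$, defined on one
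probability space. Let $a,a'\in\Z^2$. Assume that $(d,a)=(d',a')$, or that
$B(a,2R)$ and $B(a',2R)$ lie in the respective disks $\mathcal D$. Suppose that
$$
\Pb\bigl(\|F(a+\cdot)-F'(a'+\cdot)\|_{C^1(B(0,2R))}>e^{-R}\bigr)\le e^{-R}.
$$
Then $\|N_a(F)-N_{a'}(F')\|_{L^q}\le C_{A,q}R^{-A}$ for all $A$ and $q$.
\end{Lm}

{\bf Proof.} We may assume that $R$ is large. Outside an event of probability
$O(R^{-A'})$, where $A'$ is arbitrary, the following holds for both fields. The
contributing orbits lie within distance $R$ of the base point. The closed
orbits within distance $2R$ are at most $R^C$ in number, and satisfy
Proposition \ref{reg} with $\eps_1=R^{-C_{A'}}$.

Apply Lemma \ref{tube} with $\delta=e^{-R/2}$. It matches each contributing
orbit of either field with a closed orbit of the other, at Hausdorff distance
at most $2e^{-R/4}$. The matching is one-to-one, because distinct closed orbits
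of one field are at least $\eps_1^{2C_0}$ apart. By (\ref{bdry}), the partner
of a counted orbit is also counted. So the difference is $O(R^Ce^{-R/4})$. On
the exceptional event use (\ref{loc}) and H\"older's inequality. $\Box$

\medskip
Let $1\le R\le\sqrt d$. Let $N_a^R$ be the conditional expectation of $N_a$
given the noise in the complex ball $\{|\zeta-a|\le5R\}$. Obtain $F'$ from $F$
by resampling the noise outside this ball. By Lemma \ref{sup}(a), Lemma
\ref{comp} applies for large $R$, and gives
\begin{equation}\label{appr}
\|N_a-N_a^R\|_{L^q}\le C_{A,q}R^{-A}.
\end{equation}
The variables $N_a^R$ and $N_b^R$ are independent if $|a-b|>10R$. Hence
\begin{equation}\label{cov}
|\Cov(N_a,N_b)|\le C_A(1+|a-b|)^{-A}.
\end{equation}

{\bf 4.2.} Let $d\to\infty$ and $a/\sqrt d\to\xi$, where $|\xi|<K$. The
covariance kernel of the holomorphic extension of $F(a+\cdot)$ converges
locally uniformly to a kernel that depends only on $\xi$. So $F(a+\cdot)$
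converges in law in $C^1(B(0,R))$ for every $R$.

By Skorokhod's theorem, any two terms far along such a sequence can be coupled
as in Lemma \ref{comp}, with $R$ as large as we like. Therefore $\E N_a$ and
$\Cov(N_a,N_{a+b})$, for fixed $b$, are Cauchy sequences. Denote their limits
by $m(\xi)$ and $c_b(\xi)$. If $|\xi|>K$, both quantities tend to $0$, since a
contributing orbit would have diameter of order $\sqrt d$. By (\ref{loc}),
(\ref{cov}) and dominated convergence,
$$
\frac{\E\,C_d}d\to m_K=\int_{|\xi|<K}m(\xi)\,d\xi,\qquad
\frac{\Var C_d}d\to\sigma_K^2=\int_{|\xi|<K}\sum_bc_b(\xi)\,d\xi .
$$
If $m_K=0$, then (\ref{loc}) forces all $c_b$ to vanish almost everywhere, so
that $\sigma_K=0$. It remains to show that $\sigma_K>0$ and to prove the normal
approximation.

\medskip
{\bf 4.3.} We construct a local shift of $F$ that creates more limit cycles
than it destroys. We use a Chebyshev pull-back, a variant of the replication of
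Christopher and Lloyd [CL]; see [EKM].

The annulus $1/4\le|z|\le3/4$ is trapping and free of zeros for the field
$(X_1,X_2)=iz+(1/4-|z|^2)z$. Let $t_n$ be the Chebyshev polynomial of degree
$n$. Put $\Psi(x,y)=(t_n(x),t_n(y))$ and
$$
Y=\bigl(t_n'(y)\,X_1\circ\Psi,\ t_n'(x)\,X_2\circ\Psi\bigr).
$$
Then $D\Psi\cdot Y=t_n'(x)t_n'(y)\,X\circ\Psi$. The preimage of the annulus
consists of $n^2$ annuli in $[-1,1]^2$, and on them $cn\le|t_n'|\le n^2$. So
each of these annuli is free of zeros and trapping, in one direction of time,
for every field within a constant $c$ of $Y$. By the Poincar\'e--Bendixson
theorem such a field has at least $n^2$ closed orbits in the square.

For $a\in\Z^2$ with $|a|\le K\sqrt d/2$, put
$h_a=LY(\cdot-a)\beta_a\in H$. Here $L$ is a large constant, $n$ is fixed and
$d$ is large. With probability at least $1/2$, the field $F+h_a$ has $n^2$
closed orbits in $a+[-1,1]^2$. Since $\deg Y\le4n$, (\ref{beta}) gives
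\begin{equation}\label{tail}
|h_a|+|Dh_a|\le e^{-c|z-a|^2}\quad\hbox{for }|z-a|\ge x_0-1,\qquad
x_0=C\sqrt{n\log n}.
\end{equation}

We estimate the number of limit cycles of $F$ in $\mathcal D$ that may be lost.
By (\ref{loc}), the expected number meeting $B(a,x_0)$ is at most $Cn\log n$.

Now let $\gamma$ be at distance $x\ge x_0$ from $a$. Suppose that it is
$x^{-C_3}$-regular and satisfies (\ref{bdry}) with $\eps_1=x^{-C_3}$, where
$C_3$ is a large constant. By (\ref{tail}) and Lemma \ref{tube} with
$\delta=e^{-x}$, it persists for $F+h_a$ and stays in $\mathcal D$. These tubes
are disjoint from each other and from the square.

By Propositions \ref{reg} and \ref{long}, a given unit disk at distance about
$x$ from $a$ meets an orbit violating these conditions with probability
$O(x^{-10})$. By (\ref{loc}), the expected number of such orbits meeting that
disk is $O(x^{-5})$. This is summable over the plane.

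The law of $F+h_a$ is equivalent to that of $F$, so all its closed orbits are
almost surely limit cycles. Thus, for a suitable fixed $n$,
$$
\E\,C_d(F+h_a)-\E\,C_d(F)\ge n^2/2-Cn\log n\ge1 .
$$
Put $M_a=\exp(2\,{\rm Re}\langle F,h_a\rangle-\|h_a\|^2)$. By the
Cameron--Martin formula, the last inequality says that $\Cov(C_d,M_a)\ge1$.
Also
$$
\Cov(M_a,M_b)=e^{2{\rm Re}\langle h_a,h_b\rangle}-1,\qquad
|\langle h_a,h_b\rangle|\le C_ne^{-c|a-b|^2}.
$$
The last bound follows from (\ref{beta}); the region $|\zeta|\gg\sqrt d$
contributes $O(e^{-cd})$. Sum over the at least $cd$ points $a$. We get
$$
cd\le\Cov\Bigl(C_d,\sum M_a\Bigr)\le\sqrt{\Var C_d}\,\sqrt{C_nd}.
$$
Hence $\sigma_K>0$.

\medskip
{\bf 4.4.} We use the following theorem of Chen and Shao [CS, Theorem 2.7]. Let
$X_1,\dots,X_N$ be centered random variables with a dependency graph of maximal
degree $\Delta$. Suppose that $\Var\sum X_i=1$ and $\E|X_i|^3\le\theta^3$. Then
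the distribution function of $\sum X_i$ differs from the standard normal one by
at most $75\Delta^{10}N\theta^3$.

Take $R=d^{\beta/30}$, assuming $\beta<1$. By (\ref{appr}),
$\|C_d-\sum N_a^R\|_{L^2}\le d^{-1}$ for large $d$. The variables $N_a^R$ have
a dependency graph of degree $O(R^2)$. They have bounded third moments, and the
variance of their sum is of order $d$. So the normalized sum is within
$O(R^{20}d^{-1/2})$ of the normal law. By Chebyshev's inequality, replacing it
by the normalized $C_d$ changes the distribution function by $O(d^{-1/2})$
beyond this error. Theorem A is proved. $\Box$

\section{Proofs.}

In this section we prove the results of Section 2. Let $\mathcal B$ be a
Fubini--Study ball centered at $\zeta_0$. By unitary invariance and the mean
value property, for $f\in H$ and $G$ holomorphic on $\mathcal B$,
\begin{equation}\label{repr}
\int_{\mathcal B}k(\zeta_0,\zeta)G(\zeta)f(\zeta)\,dm
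=G(\zeta_0)f(\zeta_0)\int_{\mathcal B}|k(\zeta_0,\zeta)|^2dm .
\end{equation}

{\bf Proof of Lemma \ref{sup}.} (a) By (\ref{ker}),
$\E|F_U(\zeta)|^2=\int_U|k(\zeta,\cdot)|^2dm\le Ce^{-cx^2}$ for
$|\zeta-\zeta_0|\le21$. By (\ref{repr}) with $G=1$, the supremum is at most $C$
times the $L^2$ norm of $F_U$ on this ball. That norm has a Gaussian tail.

(b) The upper bounds follow from (a); say they hold with a bound $\Gamma$. At
every point, $(F,DF)$ is a uniformly nondegenerate Gaussian vector in $\Rr^6$.
Hence $\Pb(|F|\le t,\ |\det DF|\le t)\le Ct^{5/2}$. If $|F|+|\det DF|\le\nu$
somewhere, then both quantities are at most $C\Gamma^2\nu$ at a point of a grid
of mesh $\nu$. A union bound gives probability at most
$CR^2\Gamma^5\nu^{1/2}$. $\Box$

\medskip
{\bf Proof of Lemma \ref{mult}.} On $\Omega$ we have
$|G(\zeta)|\le Ce^{-|{\rm Re}\,\zeta-a|^2/w^2}$, and $m(\Omega)\le Cw^6$. If
$|z-a|\le w^2/2$, apply (\ref{repr}) to a ball of radius $cw$ about $z$, and
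estimate the rest of $\Omega$ by (\ref{ker}). If $|z-a|\ge w^2/2$, estimate
$G(z)f(z)$ and $Tf(z)$ separately. In the integral for $Tf$, use the decay of
$G$ where $|\zeta-z|\le|z-a|/2$, and (\ref{ker}) elsewhere. $\Box$

\medskip
{\bf Proof of Lemma \ref{meas}.} Let $\mathcal E\subset L^2(U)$ be the space of
restrictions of elements of $H$. Then $f=\Pi(1_U\xi)$, where $\xi$ is a
standard Gaussian vector in $\mathcal E$. In this coordinate our map is
$\xi\mapsto\xi+\lambda\mathcal A\xi+\xi_0$. Here $\mathcal A\xi$ and $\xi_0$
are the orthogonal projections to $\mathcal E$ of $1_\Omega Gf$ and
$1_\Omega Gh$. The operator $\mathcal A$ is conjugate to $T$. We have
$$
\|\mathcal A\|_{HS}^2\le\int_\Omega|G|^2\,\E|f|^2dm\le Cw^6,\qquad
\|\xi_0\|^2\le Cw^6,
$$
and the trace norm of $T$ is at most $\int_\Omega|G|\,dm\le Cw^6$.

The quantities $\langle\mathcal A\xi,\xi\rangle$, $\|\mathcal A\xi\|^2$ and
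$\langle\xi,\xi_0\rangle$ are Gaussian polynomials of degree at most two, with
$L^2$ norms at most $Cw^6$. So they are at most $Ctw^6$ outside an event of
probability $Ce^{-ct}$. This gives (a).

For (b), write $\det(I+\lambda T)=\prod(1+\lambda t_j)$, where
$\sum|t_j|\le Cw^6$. The first assertion follows. The factors with
$|t_j|\le1/2$ have product at least $e^{-Cw^6}$ in modulus. The others form a
polynomial of degree $q\le Cw^6$ with leading coefficient at least $2^{-q}$ in
modulus. By Chebyshev's theorem, its maximum modulus on an interval of length
$\kappa$ is at least $(\kappa/8)^q$. $\Box$

\medskip
{\bf Proof of Lemma \ref{tube}.} On the $\eps^C$-neighbourhood of $\gamma$, the
first two derivatives of $\arg F$ are at most $\eps^{-C}$. A transversal meets
$\gamma$ at most once. So arclength $s$ and signed normal distance $n$ are
coordinates on a neighbourhood of width $\eps^C$.

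Put $y=n/\omega(s)$, and recall that $\eps^C\le\omega\le1/\eps$. Along a curve
with $|\dot z-F|\le\delta^2$ we have
$dn/ds=\kappa n+O(\eps^{-C}(n^2+\delta^2))$. By (\ref{omega}),
$$
\frac{dy}{ds}=-\frac y\omega+O\bigl(\eps^{-C}(y^2+\delta^2)\bigr).
$$
This gives (a). For a field as in (b), the $y$-derivative of the right side is
$-1/\omega+O(\eps^{-C}\delta)\le-\eps/2$ on $V$. So the return map is a strict
contraction. $\Box$

\medskip
{\bf Proof of Lemma \ref{saddle}.} Put $B_\theta=e^{i\theta}B$.

Suppose that $\det B>0$. The function $v(z)=|Bz|^2+\det B\,|z|^2$ has
derivative $2\,{\rm tr}\,B_\theta\,|Bz|^2$ along $\dot z=B_\theta z$. Also
${\rm tr}\,B_\theta=\alpha\cos(\theta-\theta_0)$ with $\alpha\ge2\nu$. So
$|{\rm tr}\,B_{\theta_j}|\ge c\nu\eta$ for all but at most two $j$. For those
$j$ the function $v$ is strictly monotone on $\Gamma_j$, despite the angular
error $\eta^2$. This contradicts the assumptions on $\Gamma_j$. Hence $n\le2$.

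Suppose that $\det B<0$. Let $\phi=\arg z$ and
$\psi(\phi)=\arg(Be^{i\phi})-\phi$. Then $\psi'\le-1$, and $\psi$ decreases by
$4\pi$ over a full turn. On $\Gamma_j$ put $\vartheta=\psi(\phi)+\theta_j$, and
use arclength for the metric $|dz|/|z|$. Then
$$
(\log|z|)'=\cos(\vartheta+\epsilon),\qquad
\vartheta'=\psi'(\phi)\sin(\vartheta+\epsilon),\qquad|\epsilon|\le\eta^2 .
$$
If at some moment $\vartheta$ is at distance at least $2\eta^2$ from
$\pi+2\pi\Z$, then within time $C\log(1/\eta)$ it comes within $\pi/4$ of
$2\pi\Z$ and stays there. After that $|z|$ increases. So $\Gamma_j$ is not
closed. Since it reaches radius $r\eta^{C_0}$, it starts with $\vartheta$
within $2\eta^2$ of $\pi+2\pi\Z$. By time reversal, it ends with $\vartheta$
within $2\eta^2$ of $2\pi\Z$.

Use $-\psi\in\Rr/4\pi\Z$ as a coordinate on the circle $|z|=r$. The ends of
$\Gamma_j$ cut off an arc of length $\pi+O(\eta^2)$, whose endpoints are
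congruent to $\theta_j+O(\eta^2)$ modulo $\pi$. Since the curves are disjoint,
two such arcs are disjoint or nested. Nested arcs would have
$\theta_i-\theta_j=O(\eta^2)$ modulo $\pi$, which is excluded. So the arcs are
disjoint, and $n\le4$. $\Box$

\medskip
{\bf Proof of Proposition \ref{reg}.} The conclusions of Lemma \ref{sup}(b) are
invariant under rotation of $F$. So we may fix a $\nu$-tame field $F$ and
estimate the measure of the set of bad $\theta\in[0,\pi)$ for
$F_\theta=e^{i\theta}F$.

Orbits of $F_\theta$ and $F_{\theta'}$ always cross with the same sign. Hence
closed orbits belonging to different $\theta$ are disjoint.

Let $z_*$ be a zero of $F$, and let $\eta\le\nu^C$. Apply Lemma \ref{saddle} on
$B(z_*,\eta^3)$. The set of $\theta$ for which a closed orbit meets
$B(z_*,\eta^{C_0+3})$ contains no five $\eta$-separated points. So it has
measure at most $8\eta$. There are at most $R^2\nu^{-C}$ zeros. Thus, outside a
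set of $\theta$ of measure $\eps/10$, all closed orbits in $B(a,R)$ satisfy
$|F|\ge\eps_2:=(\eps/R)^C$. On them $|\kappa|$ and the curvature are at most
$\eps_2^{-C}$.

Let $\mathcal O$ be the union of the closed orbits of all $F_\theta$. Let
$\Theta:\mathcal O\to\Rr/\pi\Z$ be the corresponding value of $\theta$. The
linearized equation for the normal displacement is $n'=\kappa n+\dot\theta$. So
the $\theta$-derivative of the return map does not vanish. By the implicit
function theorem, $\mathcal O$ is open and $\Theta$ is analytic. Moreover,
$\nabla\Theta=0$ on nonhyperbolic orbits, and $|\nabla\Theta|=1/|\omega|$ on
hyperbolic ones. By Sard's theorem, for almost every $\theta$ all closed orbits
are hyperbolic. By the coarea formula, for every Borel set $E$,
\begin{equation}\label{coarea}
\int_0^\pi\sum_\gamma\int_{\gamma\cap E}|\omega|\,ds\,d\theta\le{\rm area}(E),
\end{equation}
where the sum is over the closed orbits of $F_\theta$.

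Take $E=B(a,R)$. Outside a set of $\theta$ of measure $\eps/10$, every closed
orbit in $B(a,R)$ has $\int_\gamma|\omega|\le CR^2/\eps$. We have
$|\omega'|\le\eps_2^{-C}|\omega|+1$, and the length of $\gamma$ is at least
$\eps_2^C$. It follows that $\max|\omega|\le\eps_2^{-C}$.

Finally, suppose that $\max_\gamma|z|$ is within a small $t$ of $K\sqrt d$. By
the curvature bound, an arc of $\gamma$ of length $\eps_2^C\sqrt t$ lies within
$2t$ of $\partial\mathcal D$. On it $|\omega|\ge\eps_2^C$. Apply (\ref{coarea})
to the part of this ring in $B(a,R)$, which has area $O(Rt)$. The corresponding
$\theta$ have measure at most $CR\eps_2^{-C}\sqrt t$. Take $t$ to be a large
power of $\eps/R$. $\Box$

\medskip
{\bf Proof of Proposition \ref{count}.} Put $\Lambda=R\log(1/\eps)$ and
$\delta=\eps^{5C_0}$. Call a number \emph{moderate} if it is at most
$\Lambda^C$. Let $M$ be the number of $\eps$-regular orbits.

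\emph{Step 1. A polynomial field.} Truncate the Chebyshev expansion of $F$ on a
square containing $\overline B(a,R+1)$. This gives a polynomial field
$X=(X_1,X_2)$ of degree at most $C\Lambda$ that is $\delta^3$-close to $F$ in
$C^1$.

By Lemma \ref{tube}, the $M$ tubes $\{|y|\le\delta\}$ are at mutual distance at
least $\delta$. Each contains exactly one closed orbit of $X$; we call these
the \emph{cycles}. In one direction of time, each tube traps all curves that
make an angle less than $\alpha=\delta^3$ with $X$. The tubes avoid the set
$\Sigma=\{|X|\le\eps/2\}$.

\emph{Step 2. A net.} Let $\delta_0=\delta^{C_4}$ with $C_4$ large. Choose
$q=O(\log(1/\eps))$ so that $4^q(R+1)/q!\le\delta_0$. Let $x_1,x_2$ be the
coordinates centered at $a$. Consider the Lie derivatives $X^jx_i$,
$1\le j\le q$. They have moderate degree, and by Markov's inequality they are
at most $\eps^{-Cq}$ on $\overline B(a,R+1)$. The \emph{net} is the union of
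the level curves in this disk of those that are nonconstant. We take the level
$0$ and all levels $\pm2^l$ with $\eps^{3q}/2\le2^l\le2\eps^{-Cq}$.

Consider an arc of an orbit of $X$ in $B(a,R+1)\setminus\Sigma$ whose interior
does not meet the net. It is monotone in both coordinates. So its duration $t$
is at most $\eps^{-3}$. Let $b_j=t^j\sup|X^jx_i|$ on the arc. Each $X^{j+1}x_i$
is either at most $\eps^{3q}$ on the arc, or has constant sign and varies by at
most a factor $2$. Hence $b_{j+1}\le\max(4b_j,1)$, and $b_q\le4^q(R+1)$.
Therefore
\begin{equation}\label{taylor}
\hbox{the arc is within $2\delta_0$ of its Taylor polynomial in time of degree
$q-1$.}
\end{equation}

By cylindrical decomposition [BPR], we can choose a moderate number of
\emph{vertices} with the following properties. There is a vertex in every
component of $\Sigma\cap\overline B(a,R+1)$. The rest of the net consists of a
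moderate number of disjoint analytic arcs joining vertices. Each arc is a graph
of slope at most $1$ over a coordinate axis. On each arc, every polynomial
defining the net vanishes identically or nowhere. Each arc lies in $\Sigma$ or
avoids it. In the latter case, the angle between its tangent line and $X$ is
either everywhere less than $\alpha$ or everywhere at least $\alpha$.

\emph{Step 3. A nest without vertices.} The regions into which the $M$ cycles
divide the plane form a tree. Mark the unbounded region and all regions whose
closure contains a vertex. A region that is a disk contains a zero of $X$, so
all leaves are marked. Hence there is a nest of consecutive cycles
$c_0,\dots,c_{M'+1}$ such that $M'+2\ge M/\Lambda^C$ and the closed annulus
between $c_0$ and $c_{M'+1}$ contains no vertex. This annulus avoids $\Sigma$.
We may assume that $M'\ge2$. Let $\mathcal A$ be the closed annulus between
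$c_1$ and $c_{M'}$.

An arc of the net that meets $\mathcal A$ has its ends outside $\mathcal A$, so
it meets $c_1$ or $c_{M'}$. If its angle with $X$ were less than $\alpha$, it
would be trapped in a tube and would end there at a vertex. This is impossible.
So the arc is transversal to $X$, with angle at least $\alpha$, and it crosses
each of $c_1,\dots,c_{M'}$ exactly once.

Thus the net cuts $\mathcal A$ into quadrilaterals by sections
$\sigma_1,\dots,\sigma_L$, in cyclic order, and $L$ is moderate. Parametrize
$\sigma_i$ outward by an interval $I_i$ of its coordinate axis. By the
Poincar\'e--Bendixson theorem, the flow defines increasing homeomorphisms
$h_i:I_i\to I_{i+1}$.

Among the sections are arcs of $X_1=0$ and $X_2=0$, on which $X$ has constant
direction. So every lap takes all four coordinate directions. In particular it
has length at least $c\eps^2$.

\emph{Step 4. Algebraic transition maps.} Let $\pi(s,t)$ be the Taylor
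polynomial in (\ref{taylor}) for the orbit of $\sigma_i(s)$. Let $(t,g_i(s))$
be the lexicographically least pair $(t,s')\in[0,\infty)\times I_{i+1}$ with
$|\pi(s,t)-\sigma_{i+1}(s')|\le2\delta_0$. By (\ref{taylor}) it exists, and $t$
does not exceed the true transit time. So at time $t$ the true orbit is within
$4\delta_0$ of $\sigma_{i+1}(g_i(s))$.

By transversality, the orbit crosses $\sigma_{i+1}$ within distance
$C\delta_0/\alpha$ of this point. This crossing is the exit point $h_i(s)$. A
later crossing would need a further full lap. An earlier one would give a lap
made of a very short piece and a monotone arc, and such a lap cannot take all
four directions. Hence
\begin{equation}\label{gh}
|g_i-h_i|\le C\delta_0/\alpha .
\end{equation}

The function $g_i$ is defined by a formula with a bounded number of variables
and a moderate number of polynomials of moderate degree. By effective
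quantifier elimination [BPR, Chapter 14], it consists of a moderate number of
analytic branches of algebraic functions of moderate degree. Let
$E_i\subset\Co$ consist of the break points, together with the poles, branch
points and critical points of the nonconstant algebraic functions involved.
This set has moderate size.

On a disk avoiding $E_i$, the derivative of a nonconstant branch has no zeros.
It is either constant or takes each value a moderate number of times. Bloch's
theorem, applied to $\log g_i'$, gives
\begin{equation}\label{dist}
|g_i''/g_i'|\le\Lambda^C/{\rm dist}(\cdot,E_i).
\end{equation}

\emph{Step 5. Composition.} Let $\Lambda_1$ be a sufficiently large power of
$\Lambda$. Divide each $I_i$ into a moderate number of intervals $J$, each of
length less than $\delta^2$ or at most ${\rm dist}(J,E_i)/\Lambda_1$. The total
number of division points is moderate. So there are $M''$ consecutive cycles,
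with $M''+1\ge M'/\Lambda^C$, such that for every $i$ the interval $J_i$
between the first and the last of them contains no division point. We may
assume that $M''\ge3$. Then $|J_i|\ge\delta^2$, so
$|J_i|\le{\rm dist}(J_i,E_i)/\Lambda_1$. Also $h_i(J_i)=J_{i+1}$.

Rescale each $J_i$ to $[0,1]$. By (\ref{gh}) and (\ref{dist}), each $g_i$
becomes holomorphic on $|s|\le20$, and there
$$
|g_i(s)-s|\le1/L,\qquad|g_i'|\le1+1/L .
$$
So $\mathcal G=g_L\circ\dots\circ g_1$ is holomorphic on $|s|\le10$, and
$|\mathcal G(s)-s|\le1$ there. If $C_4$ is large, then on $[0,1]$ it differs
from the true return map $h$ by at most $\delta^8$.

Consider any of our cycles other than the first and the last. By Lemma
\ref{tube}(a), one lap (in reversed time if the cycle repels) moves a boundary
point of its tube towards the cycle by at least $\delta^4$. So, in the rescaled
coordinate, $h(s)-s$ takes values above $\delta^6$ and below $-\delta^6$ on an
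interval of $\sigma_1$ inside this tube. Consequently $\mathcal G(s)-s$ has at
least $M''-2$ zeros in $[0,1]$, and exceeds $\delta^7$ at some point of
$[0,1]$. Jensen's inequality gives $M''\le C\log(1/\eps)$. Therefore $M$ is
moderate. $\Box$

\begin{thebibliography}{BMM}
\bibitem[B1]{B1} A. Brudnyi, Small amplitude limit cycles and the distribution
of zeros of families of analytic functions, Ann. of Math. 154 (2001), 227--243;
preprint version arXiv:math/9908122.
\bibitem[B2]{B2} A. Brudnyi, A Jensen inequality for a family of analytic
functions and an estimate for the average number of limit cycles, Bull. London
Math. Soc. 35 (2003).
\bibitem[BK]{BK} R. Burton and M. Keane, Density and uniqueness in percolation,
Comm. Math. Phys. 121 (1989), 501--505.
\bibitem[BMM]{BMM} D. Beliaev, M. McAuley and S. Muirhead, A central limit
theorem for the number of excursion set components of Gaussian fields, Ann.
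Probab. 52 (2024).
\bibitem[BNZ]{BNZ} G. Binyamini, D. Novikov and B. Zak, Wilkie's conjecture for
Pfaffian structures, Ann. of Math. 199 (2024).
\bibitem[BPR]{BPR} S. Basu, R. Pollack and M.-F. Roy, Algorithms in Real
Algebraic Geometry, 2nd ed., Springer, 2006.
\bibitem[CL]{CL} C. Christopher and N. Lloyd, Polynomial systems: a lower bound
for the Hilbert numbers, Proc. Roy. Soc. London Ser. A 450 (1995), 219--224.
\bibitem[CS]{CS} L. H. Y. Chen and Q.-M. Shao, Normal approximation under local
dependence, Ann. Probab. 32 (2004), 1985--2028.
\bibitem[D]{D} G. F. D. Duff, Limit-cycles and rotated vector fields, Ann. of
Math. 57 (1953), 15--31.
\bibitem[E]{E} J. \'Ecalle, Introduction aux fonctions analysables et preuve
constructive de la conjecture de Dulac, Hermann, 1992.
\bibitem[EKM]{EKM} O. Eshkobilov, S. Kadyrov and K. Mamayusupov, Limit-cycle
replication via Chebyshev pullbacks and a quadratic ceiling for separable
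schemes, arXiv:2604.12883.
\bibitem[I]{I} Yu. Ilyashenko, Finiteness Theorems for Limit Cycles, Amer.
Math. Soc., 1991.
\bibitem[KLN]{KLN} M. Krishnapur, E. Lundberg and O. Nguyen, The number of
limit cycles bifurcating from a randomly perturbed center, arXiv:2112.05672.
\bibitem[L1]{L1} E. Lundberg, Limit cycle enumeration in random vector fields,
arXiv:2007.00724.
\bibitem[L2]{L2} E. Lundberg, A quartic lower bound for the Hilbert number,
arXiv:2612.01169.
\bibitem[NS]{NS} F. Nazarov and M. Sodin, Asymptotic laws for the spatial
distribution and the number of connected components of zero sets of Gaussian
random functions, Zh. Mat. Fiz. Anal. Geom. 12 (2016), 205--278.
\bibitem[O]{O} OpenAI, Uniform bounds for planar polynomial limit cycles,
preprint, 2026.
\bibitem[Y]{Y} Y. Yomdin, Volume growth and entropy, Israel J. Math. 57 (1987),
285--300.
\end{thebibliography}
\end{document}
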